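\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{itheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\A{{\mathbb A}} \def\C{{\mathbb C}} \def\F{{\mathbb F}}
\def\P{{\mathbb P}} \def\Q{{\mathbb Q}} \def\Z{{\mathbb Z}}
\def\sO{{\mathcal O}} \def\sH{{\mathcal H}}
\def\Spec{\operatorname{Spec}} \def\Pic{\operatorname{Pic}}
\def\Frac{\operatorname{Frac}} \def\disc{\operatorname{disc}}

\begin{document}
\title{Moduli and invariants of ordinary and classical Enriques surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Complex Enriques surfaces are classified by their periods, and their moduli space is a rational quasi-affine variety [Ho78], [Na85], [Ko94], [Bo96]. The purpose of this paper is to find out what takes the place of this in characteristic $2$. There an Enriques surface is \emph{classical}, \emph{ordinary} or \emph{supersingular} according as $\Pic^\tau$ is $\Z/2$, $\mu_2$ or $\alpha_2$. In other characteristics every surface is classical.

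Liedtke [Li15] proved that the stack of suitably polarized surfaces in characteristic $2$ has two unirational components of dimension $10$. Their general members are classical and ordinary respectively, and they meet in the supersingular locus. He also raised the problem of extending the theory of periods to positive characteristic. Ekedahl, Hyland and Shepherd-Barron [EHS12] described an open part of the first component as an open piece of a $\P^1$-bundle over a period space of supersingular K3 surfaces. For the second component the closest earlier result is the Torelli theorem of Laface and Tirabassi [LT19], which is formulated in terms of canonical lifts.

Our main result determines the moduli space of ordinary surfaces. For $\theta=(\alpha,\beta,\gamma,c_0,\dots,c_6)\in\A^{10}_{\F_2}$ let $Z_\theta$ be the elliptic surface
$$y^2+wxy+\alpha y=x^3+\gamma x^2+\beta x+w^7+c_6w^6+\dots+c_0$$
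over the $w$-line. Let $\mathsf L$ be the line on which every coordinate except $c_6$ vanishes.

\begin{itheorem} (= \ref{5.6})
There is an explicit morphism $\theta$ from the stack of ordinary Enriques surfaces to $\A^{10}_{\F_2}$ that identifies its coarse moduli scheme with $\A^{10}-\mathsf L$.
\end{itheorem}

This contains both a global Torelli theorem and the surjectivity of the period map. Over an algebraically closed field, $Y\mapsto Z_{\theta(Y)}$ is a bijection from ordinary Enriques surfaces to ordinary elliptic K3 surfaces with a section and a marked fibre of type $\mathrm{II}^*$.

For classical surfaces we work over $\Z$, as Igusa did for curves of genus two [Ig60]. In \S4 we define an integral form $R$ of the ring of modular forms on the Enriques period domain. It contains a form $h$ of weight $8$, proportional to the square of Borcherds' form. Put $A=R[h^{-1}]_0$.

\begin{itheorem} (= \ref{4.3}, \ref{4.8}, \ref{4.9})

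(1) The stack of classical Enriques surfaces over $\Z$ has a coarse moduli scheme $M$. It is open in $\Spec A$, and its complement has codimension at least $2$ in every fibre.

(2) $R\otimes\Z_{(2)}$ is a polynomial ring on generators of weights $4$, $6$, $8$, $8$, $10$, $10$, $12$, $12$, $14$, $16$, $18$.

(3) For every prime $p$, including $2$, $\Spec A\otimes\Z_{(p)}$ is the quotient of $\A^{10}$ by $\mu_4$ acting with weights $(0,0,1,1,1,2,2,2,3,3)$.
\end{itheorem}

So the moduli space of ordinary surfaces and all fibres of $M$ are rational and quasi-affine. In particular, Kond\=o's rationality theorem holds for both components in characteristic $2$. Quasi-affineness (see also [Pa08]) fails where the components meet.

\begin{itheorem} (= \ref{6.1})
Two general supersingular Enriques surfaces are fibres of a smooth proper family of such surfaces over a complete irreducible curve.
\end{itheorem}

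We do not determine the complement of $M$ in $\Spec A$, and we give no invariants for supersingular surfaces.

The method is to attach to an Enriques surface in characteristic zero an elliptic K3 surface with a fibre of type $\mathrm I_4^*$, by a formula that can be analysed $2$-adically. The link between the two families goes back to Kond\=o [Ko94], who obtained it from an isomorphism of period spaces. The ring of complex modular forms is due to Vinberg [Vi18] and Wang and Williams [WW20]; see also [CMW26]. When the Enriques surface has ordinary reduction, the $\mathrm I_4^*$ fibre specializes to $\mathrm{II}^*$. When it has classical reduction, the invariants are read off from the discriminant of the K3 surface, divided by $2^{16}$.

The plan is as follows. \S1 contains general lemmas and \S2 recalls two kinds of equation for Enriques surfaces. \S3 constructs the K3 surface. Then \S\S4, 5 and 6 deal with classical, ordinary and supersingular surfaces.

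\section{Models and unit roots: general results}

Throughout, $k$ is an algebraically closed field. $O$ is a complete discrete valuation ring with algebraically closed residue field, which we enlarge without comment. An \emph{RDP-Enriques} or \emph{RDP-K3} surface is a surface with rational double points whose minimal resolution is Enriques or K3. A \emph{Cossec--Verra (CV) polarization} on an Enriques surface is a nef line bundle $L$ with $L^2=4$ and degree at least $2$ on every half-fibre. It becomes ample when the curves orthogonal to it are contracted. The Picard scheme of a family of Enriques surfaces is flat [EHS12, \S4], so line bundles extend from a fibre after a flat base change.

To show that a normal scheme is a coarse moduli scheme, we exhibit an open morphism to it from the stack that is bijective on isomorphism classes of geometric points and identifies the fields of invariant rational functions.

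\begin{lemma}\label{1.1}
(1) If two flat projective families of RDP-Enriques or RDP-K3 surfaces over $O$ have birational generic fibres, then they have birational special fibres. An isomorphism of generic fibres that respects relatively ample line bundles extends to the families.

(2) Suppose given a family of RDP-Enriques surfaces over $O$ and a CV polarization $L$ on the minimal resolution of its generic fibre. Then the contraction defined by $L$ extends to a family of RDP-Enriques surfaces with an ample CV polarization.
\end{lemma}
\begin{proof}
Simultaneous resolutions exist [Ar74] and the special fibres are not ruled, so (1) is the theorem of Matsusaka and Mumford [MM64].

For (2), extend $L$ to a smooth model. Suppose it is negative on a $(-2)$-curve $E$ of the special fibre. Then $E$ does not lift, and it contracts to a singularity $xy=(z-r)(z-r')$ with $r\ne r'$ in $O$. The other small resolution is a smooth model with the same special fibre, on which the class of $L$ has been reflected in $E$ (cf.\ [LM18, \S4]). Finitely many such steps make $L$ nef. Now take the Proj of its section ring.
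\end{proof}

For a surface $Z$ over a finite field of characteristic $2$, let $\upsilon(Z)$ be the formal sum of those reciprocal poles of its zeta function that are $2$-adic units and Weil numbers of weight $2$. Curves contribute nothing, so $\upsilon$ is a birational invariant. By Lang's theorem it takes the same value on an elliptic fibration and on its Jacobian. For projective $Z$, the unit-root part of the zeta function is computed by the \'etale cohomology $H^*(\bar Z,\Q_2)$ [BBE07].

Call a projective Gorenstein surface \emph{K3-like} if $\omega\cong\sO$, $h^0(\sO)=1$ and $h^1(\sO)=0$. Call it \emph{ordinary} if also Frobenius is bijective on $H^2(\sO)$. In a flat family of ordinary K3-like surfaces the groups $H^2(\bar Z,\Z_2)$ form a lisse sheaf of rank one, by the Artin--Schreier sequence and d\'evissage. Over a finite field let $\varepsilon(Z)\in\Z_2^*$ be the eigenvalue of Frobenius on it.

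\begin{lemma}\label{1.2}
A K3-like surface $Z$ over a finite field has $\upsilon(Z)\ne0$ if and only if it is an ordinary RDP-K3 surface, and then $\upsilon(Z)=[\varepsilon(Z)]$. So an ordinary K3-like surface is RDP-K3 if and only if $\varepsilon(Z)$ has weight $2$.
\end{lemma}
\begin{proof}
If $\upsilon(Z)\ne0$, then a resolution $\pi:\tilde Z\to Z$ of some reduced geometric component has $H^2(\tilde Z,\Q_2)\ne0$. So $\tilde Z$ has a non-zero $2$-form. The image of the trace $\pi_*\omega_{\tilde Z}\hookrightarrow\omega_Z=\sO_Z$ therefore contains a non-zero constant, and the trace is surjective. This forces $Z$ to be integral and normal with rational singularities. The rest follows from the description of the unit roots.
\end{proof}

\section{Equations for Enriques surfaces}

Let $X\to Y$ be the canonical cover, a torsor under $G=(\Pic^\tau Y)^\vee$. We use these results of Liedtke [Li15]. Every Enriques surface has a CV polarization and lifts to characteristic zero. If $Y$ is an RDP-Enriques surface with an ample CV polarization, or a family of them over $O$, then $X$ is an intersection of three $G$-invariant quadrics in $\P^5$.

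For classical surfaces the equations are $f(x)=g(y)$, where $f$ and $g$ are triples of ternary quadratic forms without base points. Thus $Y=\P^2\times_{f,\P^2,g}\P^2$. Such pairs form an affine open subscheme $V$ of $\A^{36}_\Z$, on which $H=GL_3^3$ acts. For ordinary ($a=1$) and supersingular ($a=0$) surfaces the equations are
$$y_i^2+ax_iy_i+\sum_{j<l}b_{ijl}(x_jy_l+x_ly_j)+q_i(x)=0\qquad(i=1,2,3),$$
where the $q_i$ are quadratic forms. They form an affine space $V_a=\A^{27}$. The group $H_1$ of substitutions $x\mapsto gx$, $y\mapsto gy+Ux$ acts on $V_1$. The RDP orbits in $V$ and $V_1$ correspond to polarized surfaces, and these have finite automorphism groups.

\begin{lemma}\label{2.1}
In $V_0$, $V_1$ and each geometric fibre of $V$, the members that are not RDP-Enriques have codimension at least $2$. The geometric generic member is smooth and has no $(-2)$-curve.
\end{lemma}
\begin{proof}
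Away from the fixed locus, the invariant quadrics embed $\P^5/G$ as a smooth fivefold, and $Y$ is a linear section of it. So the singular members form a proper closed subset. It is irreducible, being the image of an irreducible incidence variety.

A surface with a $(-2)$-curve has a CV polarization that is not ample: take a CV class orthogonal to the curve and reflect it into the nef cone. Such surfaces exist for each type [CDL], [KK14], so the irreducible singular locus has RDP members. It has fewer moduli than the whole space, so the generic surface has no $(-2)$-curve.
\end{proof}

The second kind of equation is Horikawa's [Ho78]. It starts from half-fibres $F_1,F_2$ with $F_1.F_2=1$. Such a pair exists if $Y$ is ordinary, if $p\ne2$, or if $Y$ has no $(-2)$-curve, and $F_1$ can be prescribed [MMV22, \S1].

\begin{lemma}\label{2.2}
Let $Y$ be a family of Enriques surfaces over a strictly henselian local ring $\Lambda$, with line bundles extending such a pair. Then $X$ contracts to a \emph{double plane} $y^2+By=C$, where $B(s,t)$ and $C(s,t)$ have bidegrees $(2,2)$ and $(4,4)$.

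(1) If $Y$ is classical, then $\mu_2$ acts with weight one on $s$, $t$ and $y$. The form $B$ is anti-invariant, $C$ is invariant, and the product $h$ of the coefficients of $1$, $s^4$, $t^4$, $s^4t^4$ in $C$ is a unit.

(2) If the closed fibre is ordinary and $\Lambda$ is flat over $\Z$, then $G$ is generated by $\sigma(s,t,y)=(-1-s,-1-t,-y-B)$. Put $S=s^2+s$, $T=t^2+t$ and $\zeta=s+t+2st$. Then $B=B_0+B_1\zeta$ and $C=C_0+C_1\zeta$, where $B_0,B_1,C_0,C_1$ have degrees at most $1,0,2,1$ in each of $S$ and $T$. The coefficient $b$ of $ST$ in $B_0$ is a unit.
\end{lemma}
\begin{proof}
The pull-back of $F_i$ is a pencil without base points, and its sections form the regular representation of $G$. This gives the action on $s$ and $t$. The pencils define a map of degree $2$ to $\P^1\times\P^1$. Its Stein factorization $\bar X$ is the canonical cover of the contraction of $Y$ by $F_1+F_2$. So $\bar X$ is a flat double cover with trivial dualizing sheaf, on which $G$ acts freely. In case (1) the group is linearly reductive, and the assertions express freeness over the four fixed points.

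In case (2), $\Gamma=H^0(\sO(2,2))$ is isomorphic to $\Lambda[\sigma]^4\oplus\Lambda$, so $H^1(\Z/2,\Gamma)=0$. The trace of $\sigma$ on $H^0(\bar X,\sO(2,2))=\Gamma\oplus\Lambda y$ is zero, so $\sigma$ acts as $-1$ on the quotient by $\Gamma$. So does the deck involution $\iota$. Hence $y$ can be chosen invariant under $\sigma\iota$, which makes $B$ and $C$ invariant. Freeness over $(\infty,\infty)$ says that $b$ is a unit.
\end{proof}

Let $\sH=\A^{17}_\Z$ be the space of pairs $(B,C)$ as in (1), graded by giving $B$ weight $1$ and $C$ weight $2$. A point of $\sH$ carries the $2$-form $\omega=ds\,dt/(2y+B)$. The changes of coordinates that preserve $\omega$ form a group of dimension $6$.

\section{The resolvent K3 surface}

By [CFS10, \S2], in any characteristic a smooth curve
$$y^2+(lt^2+mt+n)y=at^4+bt^3+ct^2+dt+e$$
has as Jacobian the Weierstrass curve with coefficients
\begin{equation}\label{jac}
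\begin{aligned}
a_1&=m,\qquad a_2=c-ln,\qquad a_3=ld+nb,\\
a_4&=bd-4ae-l^2e-lnc-n^2a,\\
a_6&=ad^2+b^2e-4ace-l^2ce-m^2ae-n^2ac-lnbd+lmbe+mnad.
\end{aligned}
\end{equation}
For a point of $\sH$, put $S=s^2$ and $T=t^2$ and apply this to the fibration by $s$. The $a_i$ are polynomials in $S$ of degree at most $i$. They define the rational elliptic surface $J$ that is the Jacobian of $|2F_1|$. In general its fibres over $S=0,\infty$ are smooth, and $\mu_2$ acts on the corresponding fibres of $X$ through subgroups $\tau_0,\tau_\infty$ of $J_0,J_\infty$. We call $(J,0,\infty,\tau_0,\tau_\infty)$, with the Weierstrass equation scaled by $\omega$, the \emph{Jacobian datum}. In characteristic $2$ the subgroups are the kernels of Frobenius.

\begin{lemma}\label{3.1}
In every characteristic, a general classical surface with a genus one fibration and an ordering of its half-fibres is determined by its Jacobian datum. Consequently $\sH$ dominates the space of such data.
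\end{lemma}
\begin{proof}
The Tate--Shafarevich group of $J$ is $\operatorname{Br}(J)=0$, so the torsor $Y$ is determined by its local classes at $0$ and $\infty$. Over $k[[s]]$ the surface $X$ is a $\mu_2$-equivariant torsor under $J$, and it is trivial if the action is forgotten. The kernel of reduction modulo $s$ is filtered by vector groups, in which $\mu_2$ has no higher cohomology. So the local class is determined by the homomorphism $\mu_2\to J_0$. Finally, pairs $(Y,\omega)$ and Jacobian data both have $11$ moduli.
\end{proof}

Suppose now that $2$ is invertible. Write $B^2+4C=D+st\ell$, where $D=D_0+D_2T+D_4T^2$ and $\ell=\ell_0+\ell_1T$, and the $D_i$ and $\ell_i$ are polynomials in $S$. Define
\begin{equation}\label{F}
\begin{aligned}
F(u,S)&=u\,\disc_T\bigl(D-uST-\ell^2/4u\bigr)\\
&=u\bigl((D_2-uS)^2-4D_0D_4\bigr)-(D_2-uS)\ell_0\ell_1+D_0\ell_1^2+D_4\ell_0^2.
\end{aligned}
\end{equation}
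Then $F=\sum_0^4f_i(u)S^i$, where the $f_i$ have degrees at most $1,2,3,2,1$ and $f_2$ is a monic cubic. The \emph{resolvent} is the Jacobian of $\eta^2=F$ over the $u$-line, namely
\begin{equation}\label{res}
\begin{gathered}
y^2=x^3+A_2x^2+A_4x+A_6,\\
A_2=f_2,\quad A_4=f_1f_3-4f_0f_4,\quad A_6=f_0f_3^2+f_1^2f_4-4f_0f_2f_4.
\end{gathered}
\end{equation}
Here $A_2,A_4,A_6$ have degrees at most $3,4,5$; write $A_{ij}$ for the coefficient of $u^j$ in $A_i$. Two such equations are \emph{equivalent} if they are related by $u\mapsto u+u_0$ and $x\mapsto x+r_1u+r_0$. The variables $u$ and $x$ have weights $2$ and $6$. Comparing leading coefficients gives
\begin{equation}\label{h}
A_{44}^2-4A_{65}=2^{16}h.
\end{equation}

The polynomial $F$ is just the Jacobian datum in other coordinates. Indeed, $J$ is $y^2=\Psi(\xi)$, where
$$\Psi(\xi)=\xi^3+D_2\xi^2+(S\ell_0\ell_1-4D_0D_4)\xi+S(D_0\ell_1^2+D_4\ell_0^2)-4D_0D_2D_4.$$
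The points $\tau_0,\tau_\infty$ lie on $\xi=-D_2$, which gives the only rational roots of $\Psi$ there when the coefficients are generic, and
\begin{equation}\label{Psi}
SF(u,S)=\Psi(uS-D_2).
\end{equation}
So Jacobian data correspond to polynomials $F$ of the above shape, up to translation of $u$ and $F\mapsto\lambda^{-2}F(u,\lambda S)$.

\begin{lemma}\label{3.2}
If $p\ne2$, a general equation of the shape \eqref{res} is equivalent to the resolvent of a point of $\sH$.
\end{lemma}
\begin{proof}
By \ref{3.1} the $f_i$ may be varied freely. Take $f_0=f_4=0$ and $f_1,f_3$ coprime quadratics. To first order, varying the $f_i$ and translating $x$ by a linear polynomial $r$ changes $A_2,A_4,A_6$ by
$$\dot f_2+3r,\qquad f_3\dot f_1+f_1\dot f_3+2f_2r,\qquad f_3^2\dot f_0+f_1f_3r+f_1^2\dot f_4.$$
These fill out the whole tangent space.
\end{proof}

In characteristic zero each equivalence class has a unique member with $A_{22}=0$ and $\deg A_4\le2$. Its eleven remaining coefficients are polynomials on $\sH_\Q$, of weights $4,6$; $8,10,12$; and $8,10,\dots,18$. Let $R_\Q$ be the ring they generate. By \ref{3.2} it is a polynomial ring.

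\begin{theorem}\label{3.3}
$R_\Q\otimes\C$ is the ring of modular forms for $O^+(N)$, where $N=U\oplus U(2)\oplus E_8(-2)$, and $h$ vanishes exactly on the discriminant. In particular, two Enriques surfaces in characteristic zero are isomorphic if and only if their resolvents are equivalent after scaling.
\end{theorem}
\begin{proof}
First let $Y$ be generic. We show that the resolvent depends only on $(Y,\pm\omega)$. By \eqref{Psi} it depends only on this and the class of $F_1$. The two discriminants of a form of bidegree $(2,2)$ are binary quartics with the same invariants [BH16, \S6.1]. So by \eqref{F} the resolvent does not change when $F_1$ and $F_2$ are interchanged.

The classes of half-fibres form one orbit under the Weyl group $W(E_{10})$. The isotropic fundamental weight $\varpi$ is fixed by nine of the simple reflections, and the tenth sends it to a class $\varpi'$ with $\varpi.\varpi'=1$. So any two half-fibres are joined by a chain in which neighbours have intersection number $1$. This proves the independence.

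Now recall from [Ho78], [Na85] that the moduli space of complex Enriques surfaces is the complement of an irreducible discriminant in the period space modulo $O^+(N)$. Every point of this complement is the period of a double plane. So is the general point of the discriminant, which occurs when a factor of $h$ vanishes. Hence the eleven coefficients are holomorphic functions of the period outside codimension $2$, and so are modular forms.

Since $N^\vee(2)\cong U^2\oplus D_8(-1)$, the ring of modular forms is freely generated in exactly these eleven weights [WW20, Theorem 1.2, type $C_8$]. So our forms generate it. The last statement follows because modular forms separate periods.
\end{proof}

\section{Invariants of classical surfaces}

Put $R=R_\Q\cap\Z[\sH]$, $A=R[h^{-1}]_0$ and $K=\Frac R$. Let $K_0\subset K$ be the subfield of weight zero; it is the field of rational invariants of Enriques surfaces over $\Q$. Let $v_p$ be the Gauss valuation on $\Q(\sH)$. Call $(Y,\omega)$ \emph{generic} if it cannot be defined over a field of transcendence degree less than $11$ over the prime field.

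\begin{lemma}\label{4.1}
Suppose that $(Y,\omega)$ is a classical family over $O$, of mixed characteristic $(0,p)$, whose special fibre is generic. Then each half-fibre on the generic fibre occurs as $F_1$ in a double plane over $O$ that reduces to a generic point of $\sH\otimes\F_p$.
\end{lemma}
\begin{proof}
The special fibre has no $(-2)$-curve, so half-fibres specialize to half-fibres and \ref{2.2} applies. The reduction has $11$ moduli, so a general change of coordinates makes its $17$ coefficients algebraically independent.
\end{proof}

Let $V^\circ\subset V$ be the RDP locus.

\begin{lemma}\label{4.2}
Every geometric point of $V^\circ$ has a closed $H$-orbit, and its stabilizer is finite modulo the central $\mathbb G_m$ that acts trivially.
\end{lemma}
\begin{proof}
Otherwise $(f,g)$ has a limit $(f^0,g^0)$ in $V$ under a one-parameter subgroup not contained in that $\mathbb G_m$. Suppose the subgroup has weights $w_1\le w_2\le w_3$ on the $x_i$. The algebra $k[x]/(f^0)$ has finite length, so its bigraded Hilbert series shows that the components of $f^0$ have weights $2w_i$. The same applies to $g^0$, so the $y_i$ also have weights $w_i$. The $w_i$ are not all equal, and the $i$th components of $f$ and $g$ contain only monomials of weight at least $2w_i$.

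If $w_2<w_3$, the third components are multiples of $x_3^2$ and $y_3^2$, and $Y$ is singular along the curve $x_3=y_3=0$. If $w_1<w_2=w_3$, then $df$ and $dg$ both vanish at $(1:0:0)$, and $Y$ has a point of embedding dimension $4$. In neither case does $Y$ have only RDPs.
\end{proof}

\begin{theorem}\label{4.3}
An open subscheme $M$ of $\Spec A$ is a coarse moduli scheme for classical Enriques surfaces over $\Z$.
\end{theorem}
\begin{proof}
Put $A'=\sO(V)^H$. By \ref{3.3} and \ref{2.1}, $A\otimes\Q=K_0\cap\sO(V_\Q)$. By \ref{4.1} the valuation of $V$ along its fibre over $p$ agrees with $v_p$ on $K_0$. So $A=K_0\cap A'$. In particular $A$ is normal.

The conjugates over $K_0$ of an element of $A'$ are its values at CV polarizations of the generic surface. Every point of codimension one in $V$ lies in $V^\circ$, so by \ref{1.1}(2) these values are integral at each such point. Hence $A'$ is integral over $A$.

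By [Se77], $A'$ is finitely generated, and two geometric points of $V$ have the same image in $\Spec A'$ exactly when their orbit closures meet. So $A$ is finitely generated, and by \ref{4.2} the fibres of $\phi:V^\circ\to\Spec A$ are finite unions of orbits of dimension $26$. By Chevalley's criterion [EGA IV, 14.4.4], $\phi$ is universally open. Let $M$ be its image.

If two points of $V^\circ(k)$ give the same Enriques surface, lift that surface to characteristic zero together with both polarizations. This shows that they have the same image. Conversely, suppose that they have the same image. Universal openness implies that the pair lifts to an $O$-point of $V^\circ\times_MV^\circ$ of generic characteristic zero. The generic fibres are birational by \ref{3.3}, so the special fibres are birational by \ref{1.1}(1).

Locally on the base, a family of Enriques surfaces has a CV polarization and so maps to $M$. These maps agree, since they agree on points and the stack is reduced [EHS12, \S4]. The resulting morphism has isomorphism classes as its fibres. So it is equidimensional, and hence open.
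\end{proof}

\begin{proposition}\label{4.4}
For odd $p$, $R[h^{-1}]\otimes\Z_{(p)}$ is a polynomial ring over $\Z_{(p)}[h^{\pm1}]$ on ten generators, whose weights are congruent modulo $8$ to $4$, $6$, $8$, $10$, $10$, $12$, $12$, $14$, $16$, $18$.
\end{proposition}
\begin{proof}
Arrange that $\deg A_4\le2$, so that $A_{65}=-2^{14}h$ by \eqref{h}. Then translate $u$ to make $A_{22}=0$ if $p\ne3$, and $A_{64}=0$ if $p=3$. The remaining coefficients are $p$-integral and generate $R_\Q[h^{-1}]$. They are algebraically independent modulo $p$ by \ref{3.2}, so they generate integrally.
\end{proof}

For the rest of this section $p=2$. The resolvent degenerates modulo $2$, so the generators must be found in another way. Put $\bar R=R/2R$. Let $K_1\supset K$ be the function field over $\Q$ of the space of Jacobian data, and $\kappa\subset\kappa_1$ the residue fields of $K\subset K_1$ at $v_2$. Thus $\kappa=\Frac\bar R$.

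Let $\mu$, of weight $2$, be the product of the two coefficients of $a_1$. Where $\mu\ne0$ we can scale $S$ and $\omega$ to make $a_1=v:=1+S$. Then modulo $2$ the surface $J$ has a unique equation
$$y^2+vxy+\alpha y=x^3+\gamma x^2+\beta x+c_0+\dots+c_6v^6.$$
(Translate $x$ to make $a_3$ constant, then $y$ to make $a_2$ and $a_4$ constant.) Its discriminant is
$$\Delta=\sum\Delta_iv^i=\alpha^4+\alpha^3v^3+(\gamma\alpha^2+\beta^2)v^4+\alpha\beta v^5+c_0v^6+\dots+c_6v^{12}.$$
Put $\mathsf P=\F_2[\mu^{\pm1},\alpha,\beta,\gamma,c_0,\dots,c_6]$. The generators are algebraically independent by \ref{3.1}. We write an element of weight $2j$ by giving its value at $\mu=1$, the factor $\mu^j$ being understood.

\begin{lemma}\label{4.5}
(1) $\bar R\subset\mathsf P$ and $\kappa_1\subset\Frac\mathsf P$.

(2) $[\kappa_1:\kappa]\ge1054$.
\end{lemma}
\begin{proof}
(1) In the coordinate $4x$ the cubic $\Psi$ is congruent to $(4x)^2(4x+a_1^2)$ modulo $2$, and $\tau_0,\tau_\infty$ correspond to its simple root. By Hensel's lemma $F$ is therefore defined over the $2$-adic completion of the ring generated by $\mu^{-1}$ and the coefficients of the $a_i$. By \ref{3.1} the $2$-adic valuation of this ring agrees with $v_2$ on $K_1$. The reductions of elements of $K_1$ are invariant under changes of Weierstrass coordinates, so they are functions of the normal form. Those of elements of $R$ are polynomials.

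(2) A generic complex Enriques surface has $527$ elliptic fibrations up to automorphism [BP83]. Each has two orderings, so $[K_1:K]\ge1054$ by \ref{3.1}. Every $K$-embedding of $K_1$ into an algebraic closure is the datum of a fibration on the generic surface. By \ref{4.1} all of them induce the same valuation. So $v_2$ has a unique extension from $K$ to $K_1$. It is unramified, since $2$ is a uniformizer, and so $[\kappa_1:\kappa]=[K_1:K]$.
\end{proof}

Let $v_1,v_2$ denote, for the moment, the roots of $v^2+uv+u$, and define
$$N(u)=\Delta(v_1)\Delta(v_2)=\sum_{j=0}^{12}N_ju^j.$$

\begin{lemma}\label{4.6}
The discriminant of $F$ with respect to $S$ is congruent to $2^{16}u^2N(u)$ modulo $2^{17}$. Hence $N_j$ lies in $\bar R$ and has weight $32-2j$, and $N_{12}=h$.
\end{lemma}
\begin{proof}
Work at the Gauss valuation, with $u$ transcendental. Put $\xi'=4x$, so that $\Psi=\xi'^3+b_2\xi'^2+8b_4\xi'+16b_6$, of discriminant $2^8\Delta$. By \eqref{Psi}, $SF$ is its value at a polynomial $\xi'(S)\equiv S^2+uS+1$ modulo $2$. So $F\equiv u(S^2+uS+1)^2$, and the roots of $F$ form two close pairs, near $S_i=1+v_i$.

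Near $S_i$ the coefficient $b_2\equiv uS_i$ is a unit. Hensel's lemma gives
$$\Psi=(\xi'-r)\bigl((\xi'-r')^2-2^6\Delta/\rho^2\bigr),\qquad r\equiv b_2,\quad r'\equiv0,\quad\rho\equiv b_2^2.$$
As $d\xi'/dS\equiv u$, the squared difference of the pair is, to leading order, $2^8\Delta(v_i)/(u^6S_i^4)$. Also $(S_1-S_2)^2\equiv u^2$ and $S_1S_2=1$. So the leading term of the discriminant is $u^6\cdot u^8\cdot2^{16}N/u^{12}$.

This discriminant is also that of the cubic in \eqref{res}. Since $A_{22}$ is even, the translation of $u$ that kills it is trivial modulo $2$. So the $N_j$ are reductions of elements of $R$. The last statement is \eqref{h}.
\end{proof}

We have $N=\sum\Delta_i^2u^i+\sum_{i<j}\Delta_i\Delta_ju^ip_{j-i}$, where $p_0=0$, $p_1=u$ and $p_j=u(p_{j-1}+p_{j-2})$. This gives $N_0=\Delta_0^2$, $N_1=0$, $N_2=\Delta_0\Delta_3$ and
\begin{align*}
N_3&=\Delta_3^2+\Delta_0(\Delta_3+\Delta_5),\\
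N_4&=\Delta_4^2+\Delta_3\Delta_4+\Delta_0(\Delta_4+\Delta_5+\Delta_6+\Delta_7),\\
N_5&=\Delta_5^2+\Delta_4\Delta_5+\Delta_3(\Delta_5+\Delta_6)+\Delta_0(\Delta_5+\Delta_9),\\
N_6&=\Delta_6^2+\Delta_5\Delta_6+\Delta_4(\Delta_6+\Delta_7)+\Delta_3(\Delta_6+\Delta_8)\\
&\qquad+\Delta_0(\Delta_6+\Delta_7+\Delta_{10}+\Delta_{11}).
\end{align*}
Define $g_4=\alpha$ and $g_6=\beta+\alpha+\alpha^2$, so that $N_0=g_4^8$, $N_2=g_4^7$ and $N_3=g_4^5g_6$. Define $g_8,g_{10},g_{12}$ by
\begin{gather*}
N_4=g_6^4+g_4^3g_6^2+g_4^4g_8,\qquad N_5=g_4g_6^3+g_4^3g_{10},\\
N_6=g_{10}^2+g_6^2g_8+g_4g_6g_{10}+g_4^2g_{12}.
\end{gather*}
Each $g_j$ has weight $j$. Substitution shows that $g_8$ and $g_{10}$ are polynomials, with
\begin{align*}
g_8&\equiv\gamma^2+\beta^2+c_0+c_1+1+\alpha(\beta+\gamma+1)\pmod{\alpha^2},\\
g_{10}&\equiv c_0+\beta(\beta+\gamma+1)\pmod\alpha.
\end{align*}
Since $N_6\equiv c_0^2+\beta^2(c_0+c_1)+\alpha\beta c_0$ modulo $\alpha^2$, it follows that $g_{12}$ is a polynomial too. When $\beta=c_0=\dots=c_5=0$ we find $g_{10}=\alpha(1+\alpha)^3$ and $N_6=0$, so that there $g_{12}\equiv\gamma^2$ modulo $\alpha$.

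\begin{lemma}\label{4.7}
The map $\Spec\mathsf P\to\A^{11}$ given by $(g_4,\dots,g_{12},N_7,\dots,N_{12})$ is generically finite of degree at most $2048$. Its image meets every prime divisor in a dense subset.
\end{lemma}
\begin{proof}
Consider the point where $g_{12}=N_{12}=1$ and the other coordinates vanish. On its fibre $N$ is a multiple of $u^{12}$, so $\Delta=c_6v^{12}$. Then $\gamma^2=1$, $\mu^6=1$ and $\mu^4c_6^2=1$. So this fibre is finite and non-empty. The map is therefore open near it, which settles dominance and the divisor $g_4=0$.

Now fix a point with $g_4\ne0$. It determines $\sum N_ju^j=g_4^8\prod_1^{12}(1+V_iu)$ and is determined by it. The elementary symmetric functions satisfy $e_1(V)=0$ and $e_2(V)=1/g_4$. Writing $\Delta=\alpha^4\prod(1+\lambda_iv)$, a point of the fibre gives a solution with $\mu\ne0$ of
\begin{equation}\label{AS}
\lambda_i^2+\lambda_i=\mu V_i,\qquad e_1(\lambda)=e_2(\lambda)=0.
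\end{equation}
Conversely, such a solution has $e_3(\lambda)=e_2(\lambda^2+\lambda)=\mu^2/g_4$, and so gives a point of the fibre with $\alpha=g_4/\mu^2$. When the $V_i$ are distinct this correspondence is an isomorphism of schemes.

Eliminate $\lambda_{12}$, and give $\lambda_i$ weight $1$ and $\mu$ weight $2$. Then \eqref{AS} consists of twelve equations of weight $2$. There is no solution at infinity, because there $e_2(\lambda)^2=\mu^2e_2(V)$. So by B\'ezout's theorem the scheme of solutions has length $2^{11}=2048$.

A solution with $\mu=0$ is the characteristic function of a subset $I$ whose order is divisible by $4$. There are $992$ of these. Near one of them $\lambda_i=1_I(i)+z_i$ with $z_i=\mu V_i+\mu^2V_i^2+\cdots$, and $e_2(\lambda)=\sum_Iz_i+e_2(z)$. This has a simple zero if $\sum_IV_i\ne0$. Otherwise $\sum_Iz_i=0$, and the zero is double because $e_2(V)\ne0$. Since $2\cdot992<2048$, some solution has $\mu\ne0$. So the image contains the whole locus $g_4\ne0$.
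\end{proof}

\begin{theorem}\label{4.8}
$\bar R=\F_2[g_4,g_6,g_8,g_{10},g_{12},N_7,\dots,N_{12}]$. So $R\otimes\Z_{(2)}$ is a polynomial ring on lifts of these elements, and $h$ can be taken to be one of them.
\end{theorem}
\begin{proof}
Call the right-hand side $\mathsf S$. Its fraction field is generated by the $N_j$, since $g_4=N_0/N_2$. So $\Frac\mathsf S\subset\kappa$, by \ref{4.6}. By \ref{4.5} and \ref{4.7},
$$[\kappa:\Frac\mathsf S]\le2048/1054<2.$$
Hence $\bar R\subset\mathsf P\cap\Frac\mathsf S$. An element of this intersection has no polar divisor on $\A^{11}$, by \ref{4.7}, so $\bar R\subset\mathsf S$. Finally, $\mathsf S$ has the same Hilbert series as $R_\Q$, and therefore as $\bar R$.
\end{proof}

\begin{corollary}\label{4.9}
For every $p$, $\Spec A\otimes\Z_{(p)}$ is the quotient of $\A^{10}$ by $\mu_4$ with weights $(0,0,1,1,1,2,2,2,3,3)$. The complement of $M$ has codimension at least $2$ in every fibre, and all fibres of $M$ are rational.
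\end{corollary}
\begin{proof}
Put $h=1$ in \ref{4.4} and \ref{4.8}. This gives the first statement, and shows that the fibres are toric and $\Q$-factorial. If $M_k$ missed a divisor, there would be a non-constant $H$-invariant function on $V_k$ with no zero on $V_k^\circ$. By \ref{2.1} it would be a unit on $V_k$. Such a unit is a constant times a monomial in the irreducible factors of the resultants of $f$ and $g$. Invariance under scaling $f$ and $g$ makes it constant.
\end{proof}

\section{Moduli of ordinary surfaces}

In this section $k$ has characteristic $2$. Each $Z_\theta$ is a K3-like Weierstrass surface with a fibre of type $\mathrm{II}^*$ at infinity. It is ordinary, because its Hasse invariant is the coefficient of $w$ in $a_1$. It fails to be RDP-K3 exactly when the equation is not minimal. That can happen only at $w=0$, and the transformation formulae show that it happens exactly when $\theta\in\mathsf L$.

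\begin{lemma}\label{5.1}
Let $\Lambda$ be a complete local ring with residue field $k$. Consider Weierstrass equations over $\Lambda[w]$ in which $a_1,a_2,a_3,a_4,a_6$ have degrees at most $1,3,3,5,7$, the top coefficients of $a_1,a_6$ are units, and those of $a_2,a_4$ lie in $2\Lambda$. Under substitutions
$$w\mapsto\nu w+w_0,\qquad x\mapsto\nu'^2x+r,\qquad y\mapsto\nu'^3y+r'x+r'',$$
with $r,r',r''$ of degrees at most $2,1,3$, each is equivalent to a unique equation
\begin{equation}\label{nf}
y^2+wxy+\alpha y=x^3+(\gamma+\epsilon w^3)x^2+(\beta+\epsilon'w^5)x+w^7+\sum_0^6c_iw^i.
\end{equation}
Here $\epsilon,\epsilon'\in2\Lambda$. Modulo $2$ the coefficients are regular functions of the original ones.
\end{lemma}
\begin{proof}
Modulo $2$, use $\nu,\nu'$ to make $a_1$ and $a_6$ monic. Then use $w_0,r,r',r''$ in turn to normalize $a_1,a_3,a_2,a_4$. Each step has a unique solution, except for one Artin--Schreier equation, whose two roots differ by inversion in the group law. So the substitutions that achieve the normal form make up an \'etale double cover, and Hensel's lemma applies.
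\end{proof}

Now take a double plane $X$ as in \ref{2.2}(2), and put $\delta=1+4S$. Regard
$$Q'=y^2+(B_0+B_1\zeta)y-C_0-C_1\zeta,\qquad Q''=\zeta^2+\zeta-S-\delta T$$
as quadrics in $\P^3$, with affine coordinates $T,\zeta,y$, over $\Lambda[S]$. Their intersection $X'$ is birational to $X/\sigma\iota$. The Hessian determinant of $Q'+wQ''$ has the form $P^2+4Q$, where $P$ is the Pfaffian. The surface
$$X'':\quad\eta^2+P\eta=Q$$
is the Jacobian of $X'$ over the $S$-line [CFS10, \S2]. Let $Z$ be the Jacobian of $X''$ over the \emph{$w$-line}, as given by \eqref{jac}.

When $2$ is inverted, the coordinates $1+2s$, $1+2t$ and $2y+B$ turn $X$ into a double plane of the first kind, with $\delta$ in the role of $S$. Completing the squares in $y$ and $\zeta$ shows that $P^2+4Q$ is a constant multiple of $F(u,\delta)$, where $u+w$ is constant. So $Z$ becomes the resolvent after an affine change of $w$, a scaling, and a translation of $x$ by a polynomial of degree at most $2$.

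It also follows that $P^2+4Q=-4\delta^2w^3+\delta Ew^2+\cdots$, where $E(S)$ has degree at most $2$. The Pfaffian is $P=\lambda w+P_0$, where $\lambda(S)$ is linear with leading coefficient congruent to $b$ modulo $2$, and $\deg P_0\le2$. Comparison modulo $4$ gives $E=\lambda^2+4E'$, and so
\begin{equation}\label{Q}
Q=-\delta^2w^3+(S\lambda^2+\delta E')w^2+Q_1w+Q_0,\qquad\deg Q_i\le4.
\end{equation}
Thus the coefficients of $S^4,S^3,S^2,S,1$ in $Q$ have degrees at most $1,2,3,3,3$ in $w$. The top coefficients of the second and the last are units, and those of the third and fourth are even. Inserting this in \eqref{jac} shows that $Z$ satisfies the hypotheses of \ref{5.1}. We define $\theta$ to be the vector $(\alpha,\beta,\gamma,c_0,\dots,c_6)$ of its normal form.

\begin{proposition}\label{5.2}
For the double plane of an ordinary Enriques surface, $X''$ and $Z_\theta$ are ordinary RDP-K3 surfaces. In particular $\theta\notin\mathsf L$. Over a finite field $\varepsilon(X)=\pm\varepsilon(Z_\theta)$.
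\end{proposition}
\begin{proof}
The conditions are open, so we can work over a finite field. The Hasse invariant of $X$ is $b$, so $\upsilon(X)=[\varepsilon(X)]$. The quotients of $X$ by $\iota$ and $\langle\sigma,\iota\rangle$ are rational, and the quotient by $\sigma$ is Enriques. These have $\upsilon=0$, so $\upsilon(X)=\upsilon(X')$.

Genus one fibrations on ordinary Enriques surfaces are elliptic [CDL, 4.10.3], and the discriminant of $Z_\theta$ is monic of degree $13$. So both passages to the Jacobian preserve $\upsilon$, and $\upsilon(X')=\upsilon(X'')=\upsilon(Z)$. The surface $X''$ is a K3-like double cover of $\P^1\times\P^1$, and $Z$ becomes $Z_\theta$ over a finite extension. Now apply \ref{1.2}.
\end{proof}

\begin{lemma}\label{5.3}
Only countably many ordinary Enriques surfaces over $k$ have a double plane with a given value of $\theta$.
\end{lemma}
\begin{proof}
An elliptic K3 surface has no multiple fibres. So $X''$ defines a $2$-torsion class in the Tate--Shafarevich group of $Z_\theta$, which is the Brauer group of its resolution. There are finitely many such classes, because $Z_\theta$ is ordinary. Each $X''$ has countably many elliptic fibrations, one of which is that over the $S$-line.

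This fibration determines the cover $s^2+s=S$, up to finitely many choices. Indeed, the Artin--Schreier class of $(a_2+a_3/a_1)/a_1^2$ is an invariant of an ordinary elliptic curve, and by \eqref{Q} it has a pole at $S=\infty$ with polar part $S$.

The pull-back of $X''$ to the $s$-line is the Jacobian of $X$. It is again an ordinary K3 surface, under which $X$ is a torsor of order at most $2$. So there are countably many possibilities for $X$, and each has countably many involutions.
\end{proof}

\begin{lemma}\label{5.4}
Two double planes as in \ref{2.2}(2), over a ring $O$ of mixed characteristic, give the same point $\theta\in O^{10}$ if and only if their generic fibres give isomorphic Enriques surfaces.
\end{lemma}
\begin{proof}
If the Enriques surfaces are isomorphic, then so are the resolvents, by \ref{3.3}. By \ref{5.2} and \ref{1.1}(1) the isomorphism extends to the Weierstrass models over $O$. It is a substitution of the kind allowed in \ref{5.1}, since it is so on the generic fibre. So the normal forms agree.

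For the converse it is enough, by \ref{3.3}, to show that $\theta$ determines $\epsilon$ and $\epsilon'$. Complete the square in \eqref{nf}. There is $\rho\in O[1/2]$ such that, after $x\mapsto x+\rho w^2$, the coefficients of $x$ and $1$ in the resulting cubic have degrees at most $4$ and $5$. This says that
$$2\epsilon\rho+\epsilon'=0,\qquad\epsilon\rho^2+\epsilon'\rho+1=0,\qquad4\rho^3+\rho^2+4c_6=0.$$
So $\epsilon\rho^2=1$, and $\rho\notin O$. The last equation has exactly one root outside $O$. Hence $c_6$ determines $\rho$, $\epsilon$ and $\epsilon'$.
\end{proof}

\begin{proposition}\label{5.5}
$\theta$ defines a flat morphism from the stack of ordinary Enriques surfaces to $\A^{10}_{\F_2}$. It is injective on isomorphism classes and generically \'etale.
\end{proposition}
\begin{proof}
We can take $k$ uncountable. An ordinary surface $Y$ has $h^0(T_Y)=h^2(T_Y)=0$ and $h^1(T_Y)=10$, so its universal deformation ring is $\Lambda=W(k)[[t_1,\dots,t_{10}]]$. A pair $F_1,F_2$ extends over a $\mu_2^2$-torsor $\Spec\Lambda'\to\Spec\Lambda$, and this gives $\theta\in\Lambda'^{10}$. By \ref{5.4} the value of $\theta$ at a point of characteristic zero depends only on the surface. So the components of $\theta$ lie in $\Lambda'\cap\Lambda[1/2]=\Lambda$, and do not depend on the pair. Modulo $2$ they are algebraic functions on a flat cover of the stack, so they descend to the stack.

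Each isomorphism class meets an \'etale chart in a countable set. So by \ref{5.3}, $\theta$ is quasi-finite on the chart. Hence the map $\Theta$ from $\Spec\Lambda$ to the completion of $\A^{10}_{W(k)}$ at $\theta(Y)$ is finite. It is flat, as both sides are regular of the same dimension.

Suppose that $\theta(Y)=\theta(Y')$. Both maps $\Theta$ are surjective, so $Y$ and $Y'$ have lifts over some $O$ with the same $\theta\in O^{10}$. Their generic fibres are isomorphic by \ref{5.4}. So $Y\cong Y'$, by \ref{1.1}(1).

Finally let $Y$ be generic. It has no $(-2)$-curve, and its automorphism group is the $2$-congruence subgroup of $W(E_{10})$ [Ma19, Theorem B]. That subgroup acts on every Enriques surface without $(-2)$-curves [Ma19, \S1], so every automorphism of $Y$ extends to every lift. Two lifts with the same $\theta$ are isomorphic over $O$, by \ref{5.4} and \ref{1.1}(1). They are therefore isomorphic as deformations of $Y$. So $\Theta$ has degree one.
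\end{proof}

\begin{theorem}\label{5.6}
The image of $\theta$ is $\A^{10}-\mathsf L$, and this is the coarse moduli scheme of ordinary Enriques surfaces.
\end{theorem}
\begin{proof}
By \ref{5.2} and \ref{5.5} the image is open in $\A^{10}-\mathsf L$, and it remains to show that it contains every closed point. Take $k=\bar\F_2$.

The morphism $\theta$ is defined on the smooth members of $V_1$. It extends over the RDP members by simultaneous resolution and normality, and then to all of $V_1$ by \ref{2.1}. The image of the RDP members misses no divisor. Otherwise an equation of that divisor would pull back to a non-constant polynomial on $V_1$ with zeros only in codimension $2$.

Put $A_1=\sO(V_1)^{H_1}$. We claim that $A_1$ is integral over $k[\theta]$. By flatness, the local ring of any prime divisor of $\A^{10}$ is dominated by a ring $O$ that carries a smooth family with the given $\theta$. By injectivity, the conjugates over $k(\theta)$ of an element of $A_1$ are its values at CV polarizations of the generic fibre. These lie in $O$, by \ref{1.1}(2). This proves the claim.

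Next, $V_1\to\Spec A_1$ is surjective. To see this, let $\mathsf U\subset H_1$ be the normal subgroup $y\mapsto y+Ux$, and let $V_1'\subset V_1$ be the subspace where the $q_i$ have no square terms. The substitution $U$ changes the coefficient of $x_j^2$ in $q_i$ by $U_{ij}^2$ plus terms linear in $U$. So $\mathsf U\times V_1'\to V_1$ is finite and faithfully flat, and $\mathsf U$ induces a finite flat groupoid on $V_1'$. Its quotient is $\Spec\sO(V_1)^{\mathsf U}$, which is therefore of finite type and covered by $V_1$. The remaining group $GL_3$ is reductive, and surjectivity follows. Hence $\theta:V_1\to\A^{10}$ is surjective.

For every $z\in V_1$ the intersection of quadrics $X_z$ is K3-like. Its Hasse invariant is the coefficient of $\prod x_iy_i$ in the product of the three quadrics. This is $1$, since the terms involving the $b_{ijl}$ cancel in pairs. So $H^2(X_z,\Z_2)$ and $H^2(Z_{\theta(z)},\Z_2)$ form two lisse sheaves of rank one on $V_1$. By \ref{5.2} their Frobenius eigenvalues agree up to sign on a dense open set. By Chebotarev's theorem their squares are isomorphic on all of $V_1$.

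Now suppose that $\theta(z)\notin\mathsf L$. Then $\varepsilon(Z_{\theta(z)})$ has weight $2$, and so $\varepsilon(X_z)$ does too. By \ref{1.2}, $X_z$ is an RDP-K3 surface. Its quotient by the free action of $\Z/2$ is an ordinary RDP-Enriques surface with invariant $\theta(z)$.
\end{proof}

\section{Complete families of supersingular surfaces}

\begin{theorem}\label{6.1}
Any two general supersingular Enriques surfaces are fibres of a smooth proper family of supersingular Enriques surfaces over a complete irreducible curve. The total space is an algebraic space.
\end{theorem}
\begin{proof}
The substitution $x\mapsto\lambda x$ acts on $V_0$, with weight $1$ on the $b_{ijl}$ and weight $2$ on the coefficients of the $q_i$. Take the former to be linear forms on $\P^1$ and the latter quadratic forms. The three quadrics then define a flat family in a $\P^5$-bundle over $\P^1$, with a free action of a twisted form of $\alpha_2$.

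Evaluation at a point of $\P^1$ maps the vector space of such choices onto $V_0$. So by \ref{2.1} the choices for which a given fibre of the quotient is not RDP-Enriques have codimension at least $2$. Hence for a general choice every fibre is RDP-Enriques, and almost all are smooth. Evaluation at two points maps onto $V_0\times V_0$, so two of the fibres are arbitrary general surfaces. A finite cover of $\P^1$ admits a simultaneous resolution [Ar74].
\end{proof}

Supersingular surfaces have nine moduli, so these families are not isotrivial. By \ref{4.3} and \ref{5.6}, a complete connected family all of whose fibres are classical, or all ordinary, has isomorphic fibres.

\begin{thebibliography}{MMV22}
\bibitem[Ar74]{Ar74} M. Artin, Algebraic construction of Brieskorn's resolutions, J. Algebra 29 (1974).
\bibitem[BP83]{BP83} W. Barth, C. Peters, Automorphisms of Enriques surfaces, Invent. Math. 73 (1983).
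\bibitem[BBE07]{BBE07} P. Berthelot, S. Bloch, H. Esnault, On Witt vector cohomology for singular varieties, Compos. Math. 143 (2007).
\bibitem[BH16]{BH16} M. Bhargava, W. Ho, Coregular spaces and genus one curves, Camb. J. Math. 4 (2016).
\bibitem[Bo96]{Bo96} R. Borcherds, The moduli space of Enriques surfaces and the fake monster Lie superalgebra, Topology 35 (1996).
\bibitem[CMW26]{CMW26} A. Clingher, A. Malmendier, B. Williams, Orthogonal modular forms and E-string limits for $U\oplus D_8(-1)$-polarized K3 surfaces, arXiv:2609.37420.
\bibitem[CDL]{CDL} F. Cossec, I. Dolgachev, C. Liedtke, Enriques surfaces I, Springer.
\bibitem[CFS10]{CFS10} J. Cremona, T. Fisher, M. Stoll, Minimisation and reduction of 2-, 3- and 4-coverings of elliptic curves, Algebra Number Theory 4 (2010).
\bibitem[EGA IV]{EGA} A. Grothendieck, \'El\'ements de g\'eom\'etrie alg\'ebrique IV, Publ. Math. IH\'ES 28 (1966).
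\bibitem[EHS12]{EHS12} T. Ekedahl, J. M. E. Hyland, N. I. Shepherd-Barron, Moduli and periods of simply connected Enriques surfaces, arXiv:1210.0342.
\bibitem[Ho78]{Ho78} E. Horikawa, On the periods of Enriques surfaces I, II, Math. Ann. 234, 235 (1978).
\bibitem[Ig60]{Ig60} J. Igusa, Arithmetic variety of moduli for genus two, Ann. of Math. 72 (1960).
\bibitem[KK14]{KK14} T. Katsura, S. Kond\=o, A 1-dimensional family of Enriques surfaces in characteristic 2 covered by the supersingular K3 surface with Artin invariant 1, arXiv:1411.3079.
\bibitem[Ko94]{Ko94} S. Kond\=o, The rationality of the moduli space of Enriques surfaces, Compos. Math. 91 (1994).
\bibitem[LT19]{LT19} R. Laface, S. Tirabassi, On ordinary Enriques surfaces in positive characteristic, arXiv:1908.09700.
\bibitem[Li15]{Li15} C. Liedtke, Arithmetic moduli and lifting of Enriques surfaces, J. reine angew. Math. 706 (2015).
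\bibitem[LM18]{LM18} C. Liedtke, Y. Matsumoto, Good reduction of K3 surfaces, Compos. Math. 154 (2018).
\bibitem[Ma19]{Ma19} G. Martin, Automorphisms of unnodal Enriques surfaces, arXiv:1908.00049.
\bibitem[MMV22]{MMV22} G. Martin, G. Mezzedimi, D. C. Veniani, On extra-special Enriques surfaces, arXiv:2201.05481.
\bibitem[MM64]{MM64} T. Matsusaka, D. Mumford, Two fundamental theorems on deformations of polarized varieties, Amer. J. Math. 86 (1964).
\bibitem[Na85]{Na85} Y. Namikawa, Periods of Enriques surfaces, Math. Ann. 270 (1985).
\bibitem[Pa08]{Pa08} G. Pappas, Grothendieck--Riemann--Roch and the moduli of Enriques surfaces, Math. Res. Lett. 15 (2008).
\bibitem[Se77]{Se77} C. S. Seshadri, Geometric reductivity over arbitrary base, Adv. Math. 26 (1977).
\bibitem[Vi18]{Vi18} E. B. Vinberg, On some free algebras of automorphic forms, Funct. Anal. Appl. 52 (2018).
\bibitem[WW20]{WW20} H. Wang, B. Williams, On some free algebras of orthogonal modular forms, Adv. Math. 373 (2020).
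\end{thebibliography}
\end{document}
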